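\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\newcommand{\bbR}{\mathbb{R}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\bbD}{\mathbb{D}}
\newcommand{\s}{\mathrm{s}}
\newcommand{\veps}{\varepsilon}
\DeclareMathOperator{\Cp}{Cap}
\DeclareMathOperator{\lcap}{cap}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Ima}{Im}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\begin{document}

\title[Between Szeg\H{o}'s Two Theorems]{Between Szeg\H{o}'s Two Theorems:
Toeplitz Determinants and Power Decay of Verblunsky Coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine, up to absolute constant factors, the remainder in Szeg\H{o}'s limit
theorem for every measure in the Szeg\H{o} class. For $0<\gamma<1$, this gives
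necessary and sufficient conditions on the measure for
$\sum n^\gamma|\alpha_n|^2<\infty$, and for $\sum_{k\ge n}|\alpha_k|^2=O(n^{-\gamma})$.
\end{abstract}

\maketitle

\section{Introduction}\label{s1}

Two classical theorems translate square summability of recursion coefficients into a
property of the orthogonality measure, with no loss in either direction. Szeg\H{o}'s
theorem does this for $\sum|\alpha_n|^2$, and the strong Szeg\H{o} theorem for
$\sum n|\alpha_n|^2$. This paper supplies the corresponding theorems for the weights
$n^\gamma$ with $0<\gamma<1$.

Let $\mu$ be a probability measure on $\partial\bbD$ with infinite support. Its
orthonormal polynomials obey
\[
\rho_n\varphi_{n+1}(z)=z\varphi_n(z)-\bar\alpha_n\varphi_n^*(z),\qquad
\varphi_n^*(z)=z^n\,\overline{\varphi_n(1/\bar z)},
\]
where $\alpha_n\in\bbD$ are the Verblunsky coefficients and $\rho_n^2=1-|\alpha_n|^2$.
Through $z=e^{2\pi ix}$, we regard $\mu$ as a measure of period one on $\bbR$, and write
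\[
d\mu=w(x)\,dx+d\mu_\s,\qquad g=\log w .
\]
The Szeg\H{o} condition is $g\in L^1(0,1)$. Our models are the following two sum rules.

\begin{theorem}[Szeg\H{o}, Verblunsky; Golinskii--Ibragimov \cite{GI}; see Chapters 2
and 6 of \cite{OPUC}]\label{T1.1}
One always has
\begin{equation}\label{sz1}
\sum_{k=0}^\infty\log\rho_k^{-2}=-\int_0^1g\,dx .
\end{equation}
If the Szeg\H{o} condition holds and $\mu_\s=0$, then
\begin{equation}\label{sz2}
\sum_{k=0}^\infty(k+1)\log\rho_k^{-2}=\sum_{k=1}^\infty k|\hat g(k)|^2 .
\end{equation}
Otherwise, the left side of \eqref{sz2} is infinite.
\end{theorem}

Assume the Szeg\H{o} condition. Let $\Delta_n(\mu)$ be the $n\times n$ Toeplitz
determinant of $\mu$, and let $\delta_n=\sum_{k\ge n}\log\rho_k^{-2}$. Since
$\Delta_n=\prod_{j<n}\prod_{k<j}\rho_k^2$, the remainder in Szeg\H{o}'s limit theorem is
\begin{equation}\label{Rn}
R_n\equiv\log\Delta_n(\mu)-n\int_0^1g\,dx=\sum_{j=0}^{n-1}\delta_j
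=\sum_{k=0}^\infty\min(k+1,n)\log\rho_k^{-2}.
\end{equation}
Theorem~\ref{T1.1} computes $R_1$ and $\lim R_n$. We will estimate every $R_n$ from both
sides by the sum of two quantities. The first measures the oscillation of $g$:
\begin{equation}\label{An}
A_n=A_n(g)=\int_0^1\!\int_\bbR
\min\biggl(\frac{|g(x)-g(y)|}{|x-y|+1/n}\,,\,n\biggr)^{2}dy\,dx .
\end{equation}

The second measures the peaks of $\mu$. For a closed interval $I\subset\bbR$, let $f_I$
denote the mean of a function $f$ over $I$. For compact $E\subset I$, put
\[
\Cp_I(E)=\frac1{\log(|I|/\lcap E)},\qquad \Cp_I(\emptyset)=0,
\]
where $\lcap$ is logarithmic capacity.

\smallskip
\noindent{\bf Definition.} Let $\lambda>0$. A set $E\subset I$ is {\em $\lambda$-thick} if it
is a finite, possibly empty, union of closed intervals of length at least
$e^{-\lambda}|I|$. We set
\begin{equation}\label{cdef}
c(I,\lambda)=\inf\bigl\{\Cp_I(E)\bigm| E\text{ is $\lambda$-thick, }
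\mu(I\setminus E)\le|I|\,e^{\lambda+g_I}\bigr\}.
\end{equation}
With $I_{x,\lambda}$ the interval of center $x$ and length $(1+\lambda)/n$, we set
\begin{equation}\label{Bn}
B_n=n\int_0^1\!\int_0^\infty c(I_{x,\lambda},\lambda)\,d\lambda\,dx .
\end{equation}

\smallskip
Thus $c(I,\lambda)$ is the capacity of what must be discarded to bring the mean of $\mu$
on $I$ down to $e^\lambda$ times the geometric mean of $w$. One may enlarge $E$ slightly
so that its endpoints divide $I$ in rational ratios, so $c$ is a Borel function. By
Jensen's inequality,
\[
H(I)\equiv\log\frac{\mu(I)}{|I|}-g_I\ge0 .
\]
An interval of length $\ell$ has logarithmic capacity $\ell/4$. So a nonempty
$\lambda$-thick set has $(\lambda+2)^{-1}\le\Cp_I(E)\le1$, and
\begin{equation}\label{cH}
c(I,\lambda)=0\ \text{ if }\lambda\ge H(I),\qquad
\frac1{\lambda+2}\le c(I,\lambda)\le1\ \text{ if }\lambda<H(I).
\end{equation}

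Our main result is

\begin{theorem}\label{T1.2}
There is an absolute constant $C$ such that, for every $\mu$ obeying the Szeg\H{o}
condition and every $n\ge1$,
\begin{equation}\label{main}
C^{-1}(A_n+B_n)\le R_n\le C(A_n+B_n).
\end{equation}
\end{theorem}

No bound on $w$ is assumed, and $\mu_\s$ is arbitrary. Two equivalences follow.

\begin{theorem}\label{T1.3}
For $0<\gamma<1$, the following are equivalent:
\begin{enumerate}
\item $\sum_n n^\gamma|\alpha_n|^2<\infty$.
\item The Szeg\H{o} condition holds and $\sum_n n^{\gamma-2}(A_n+B_n)<\infty$.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{T1.4}
For $0<\gamma<1$, the following are equivalent:
\begin{enumerate}
\item $\sum_{k\ge n}|\alpha_k|^2=O(n^{-\gamma})$.
\item The Szeg\H{o} condition holds and $A_n+B_n=O(n^{1-\gamma})$.
\end{enumerate}
Similarly, $\sum_{k\le n}k|\alpha_k|^2=O(\log n)$ if and only if the Szeg\H{o} condition
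holds and $A_n+B_n=O(\log n)$.
\end{theorem}

{\it Remark.} The last assertion is an averaged form of the endpoint $\gamma=1$. We do
not characterize the stronger condition $\delta_n=O(1/n)$.

\smallskip
The term $B_n$ can be computed in examples. In Section~\ref{s4}, we show that adding a
regular $d$-dimensional Cantor measure to Lebesgue measure gives
$\delta_n\asymp n^{d-1}(\log n)^{2-d}$. We also show that $\delta_n=O(n^{-\gamma})$ forces
$\mu_\s$ to live on a set of packing dimension at most $1-\gamma$.

Our method has some resemblance to the work of Damanik and Simon \cite{DS} on exponential decay.
They strip coefficients, and they carry the Jost function, or the inverse Szeg\H{o}
function, across the circle by an identity involving its reflection. The reflected
factors have one-sided Laurent series. So in $L^2$ of a circle of radius $R$, each
stripped Verblunsky coefficient is worth one factor of $R$. With power decay, the
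Szeg\H{o} function has in general no continuation. In Section~\ref{s2}, we apply a
reflection identity instead to the $n$ coefficients that were stripped off. We work near each
interval $I_{x,\lambda}$, with $\log R$ proportional to its length, so that the factor
$R^n$ is affordable. This gives the lower bound in \eqref{main}.

The upper bound is proved in Section~\ref{s3}. In \cite{DS}, poles of the $m$-function
must be cancelled by zeros of the Jost function. Here, peaks of $\mu$ must be cancelled
by small values of polynomials, and capacity measures the cost. Where \cite{DS} iterates
a contraction, we use an inequality for determinants. Appendix~\ref{App} contains
four real-variable lemmas used in both directions.

The rate at which $\delta_n$ tends to zero is an old problem of prediction theory, since
$e^{\delta_n}$ is the ratio of the mean square errors of prediction from $n$ observations
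and from the whole past; see the survey \cite{BG}. Exponential rates were characterized
by Grenander--Rosenblatt \cite{GR} and Nevai--Totik \cite{NT}. After work of Baxter
\cite{Bax}, Ibragimov \cite{Ib} characterized power rates $n^{-\gamma}$ in the range
$\gamma>1$, where $\mu_\s=0$ and $w$ is continuous and positive. For $\gamma<1$, the
results we know of concern special classes of weights \cite{Ib,Go,BG}, and we know of no
earlier criterion valid for all measures. The usual quadratic approximation to $R_n$,
namely $\sum_{k\ge1}\min(k,n)|\hat g(k)|^2$ (see \cite{KR} for a recent account), cannot
provide one: it ignores $\mu_\s$, and it is infinite if $g\notin L^2$.

Singular parts do occur under condition (1) of Theorem~\ref{T1.3}
(\cite{DK}; \cite[Section~2.12]{OPUC}). Damanik--Guo--Ong \cite{DGO}, proving a conjecture
of Simon, showed that they have Hausdorff dimension at most $1-\gamma$. A Poisson version
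of $H(I)$ is the entropy function of Bessonov--Denisov \cite{BD}. Capacities of sets
carrying most of the mass were used for different questions by Stahl--Totik \cite{ST},
and by Borichev--Kononova--Sodin \cite{BKS} to describe superexponential decay of
$\rho_0\cdots\rho_n$.

\section{Stripping and Reflection}\label{s2}

In this section, we prove that $A_n+B_n\le CR_n$. We first fix notation for the rest of
the paper.

Periodic means of period one, and $C$ denotes absolute constants. Integrals with no
indicated domain are over $[0,1)$. The interval $5I$ is concentric with $I$ and five times
as long. For a periodic positive measure $\eta$, we put $|\eta|=\eta([0,1))$, so that
$\int\eta(I+x)\,dx=|I|\,|\eta|$. For periodic $f$, let
\begin{equation}\label{Douglas}
\|f\|^2=\frac12\sum_{k\in\bbZ}|k|\,|\hat f(k)|^2
=\frac1{8\pi^2}\int_0^1\!\int_\bbR\frac{|f(x)-f(y)|^2}{(x-y)^2}\,dy\,dx .
\end{equation}
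Let $P_yf(x)$ be the Poisson extension of $f$ to $x+iy$, and define the measure
\[
\eta_f(I)=\int_I\int_0^\infty|\nabla P_yf|^2\,dy\,dx,\qquad |\eta_f|=4\pi\|f\|^2 .
\]
The Poincar\'e and trace inequalities for a square give
\begin{equation}\label{Poin}
\frac1{|I|}\int_I|f-f_I|^2\,dx+\frac1{|I|^2}\int_I\int_0^{|I|}|P_yf-f_I|^2\,dy\,dx
\le C\eta_f(I).
\end{equation}

We use two convex functions,
\[
\Psi(t)=\sqrt{1+t^2}-1\asymp\min(t^2,|t|),\qquad \chi(t)=e^t-1-t .
\]
They obey $|t|\le1+\Psi(t)$ and
\begin{gather}
\Psi(t)\le C\chi(t),\qquad |t|\le1+\chi(t),\qquad e^t\le2+2\chi(t),\label{chi1}\\
\chi(a+t)\le C(a^2+\chi(t))\quad\text{for }|a|\le1.\label{chi2}
\end{gather}
Direct minimization shows that
\begin{equation}\label{Hvar}
|I|\,H(I)=\min_{t\in\bbR}\biggl[\int_I\chi(g-t)\,dx+e^{-t}\mu_\s(I)\biggr].
\end{equation}

Now fix $n$. The probability measure with Verblunsky coefficients
$\alpha_0,\dots,\alpha_{n-1},0,0,\dots$ is $e^u\,dx$, where
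\[
p(\zeta)=\varphi_n^*(e^{2\pi i\zeta}),\qquad u=-\log|p|^2\ \text{ on }\bbR
\]
(see \cite[Theorem~1.7.8]{OPUC}). The function $p$ has no zeros in $\Ima\zeta\ge0$, so
$P_yu(x)=-\log|p(x+iy)|^2$. We remove these $n$ coefficients from $\mu$ by setting
\[
d\nu=e^{-u}\,d\mu,\qquad f=g-u,\qquad d\tau=\chi(f)\,dx+d\nu_\s .
\]

\begin{proposition}\label{P2.1}
$R_n=\|u\|^2+n|\tau|$.
\end{proposition}

\begin{proof}
Since $\varphi_n$ is normalized, $|\nu|=1$, so $|\tau|=-\int f\,dx$. This equals
$\delta_n$, by \eqref{sz1} for $\mu$ and for $e^u\,dx$. By \eqref{sz2} for $e^u\,dx$, we
have $\|u\|^2=\sum_{k<n}(k+1)\log\rho_k^{-2}$. Now use \eqref{Rn}.
\end{proof}

A bound on $\|u\|$ gives no pointwise control of $u$, and we need such control to
integrate against $\nu$. We obtain it by continuing $p$ across the real axis.

\begin{theorem}\label{T2.2}
There is a periodic measure $\eta_1$, with $|\eta_1|\le C\|u\|^2$, such that the following
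hold for every interval $I$. Let $q=e^{u_I/2}p$.
\begin{enumerate}
\item[{\rm(i)}] If $0<r\le|I|$ and $\zeta$ is a complex number with $\dist(\zeta,I)\le r$,
then
\[
\log|q(\zeta)|\le C\bigl(nr+r^{-1}|I|\,\eta_1(5I)^{1/2}\bigr).
\]
\item[{\rm(ii)}] If $|I|=1/n$ and $\eta_1(5I)\le\veps_0$, where $\veps_0>0$ is an absolute
constant, then $|u'|\le Cn\,\eta_1(5I)^{1/2}$ on $I$.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $p^\sharp(\zeta)=\overline{p(\bar\zeta)}$. With $z=e^{2\pi i\zeta}$, we have
\begin{equation}\label{refl}
p^\sharp=sp,\qquad s=z^{-n}\,\frac{\varphi_n(z)}{\varphi_n^*(z)} .
\end{equation}
Since $\varphi_n/\varphi_n^*$ is a Blaschke product,
\begin{equation}\label{onesided}
\hat s(k)=0\ \text{ for }k<-n,\qquad |s(x+iy)|\le e^{2\pi ny}\ \text{ for }y\ge0 .
\end{equation}
On $\bbR$, we have $s=e^{i\tilde u}$, where $\tilde u$ is the conjugate function of $u$. So
$\|s\|\le\|\tilde u\|=\|u\|$ by \eqref{Douglas}. Because the series of $s$ is one-sided, this
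bound persists off the axis:
\[
\int_0^1\!\int_0^{1/n}|s'|^2\,dy\,dx
=\sum_{k\ge-n}(2\pi k)^2|\hat s(k)|^2\int_0^{1/n}e^{-4\pi ky}\,dy\le C\|u\|^2 .
\]
We may therefore take $\eta_1(I)=\eta_u(I)+\int_I\int_0^{1/n}|s'|^2\,dy\,dx$.

\smallskip
(i) The disk of radius $r$ about $\zeta$ lies in $5I\times[-2r,2r]$. By \eqref{refl} and
\eqref{onesided}, at its points $x+iy$,
\[
\log|q(x+iy)|^2\le u_I-P_{|y|}u(x)+8\pi nr .
\]
Since $\log|q|$ is subharmonic, $\log|q(\zeta)|^2$ is at most the mean of the right side
over the disk. We estimate this mean by the Schwarz inequality and \eqref{Poin} for $5I$,
which also gives $|u_I-u_{5I}|^2\le C\eta_u(5I)$. This proves (i).

\smallskip
(ii) Take $\veps_0\le1$ and let $N=\{\zeta\mid\dist(\zeta,I)\le1/n\}$. By (i), $|q|\le C$ on
$N$. At a point $\zeta=x+iy$ in the upper half of $N$,
\[
|q'(\zeta)|=|q|\,|p'/p|\le C|\nabla P_yu|,\qquad
|q'(\bar\zeta)|=|(sq)'(\zeta)|\le C(|s'|+|\nabla P_yu|).
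\]
Hence $\iint_N|q'|^2\le C\eta_1(5I)$. Since $q'$ is entire, the mean value inequality gives
$|q'|\le Cn\,\eta_1(5I)^{1/2}$ on $I$. At some point of $I$ we have $u=u_I$, that is,
$|q|=1$. So for small $\veps_0$, $|q|\ge\frac12$ on $I$. Finally, $|u'|\le2|q'/q|$.
\end{proof}

\begin{proof}[Proof of the lower bound in Theorem~\ref{T1.2}]
By Lemma~\ref{LA.1}, \eqref{chi1} and Proposition~\ref{P2.1},
\[
A_n\le C\Bigl(\|u\|^2+n\int\Psi(f)\,dx\Bigr)\le CR_n .
\]

We turn to $B_n$. We will choose a small absolute constant $\veps$, and then a large
absolute constant $\lambda_0\ge8/\veps$. Lemma~\ref{LA.2}, applied to $u$ and $\veps$,
gives a function $v$ and a measure $\eta_2$. Put $h=u-v$ and $\eta=\eta_1+\eta_2+n\tau$.
Since $A_n(u)\le8\pi^2\|u\|^2$,
\begin{equation}\label{budget}
\|h\|^2+n\int\Psi(h)\,dx+|\eta|\le C\veps^{-1}R_n .
\end{equation}
Write $I=I_{x,\lambda}$, so that $n|I|=1+\lambda$. We split the integral \eqref{Bn} into
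three parts.

\smallskip
\noindent\underline{Part 1: $\lambda\ge\lambda_0$ and $\eta(5I)\le\veps^4(1+\lambda)^2$.}
Here $\tau(I)/|I|\le2\veps^4\lambda$. By \eqref{chi1}, $\nu(I)\le6\lambda|I|$. Each of
\[
|g_I-u_I|,\qquad \sup_I|v-u_I|,\qquad \sup_{\dist(\zeta,I)\le\veps|I|}\log|q(\zeta)|
\]
is at most $C\veps\lambda$, with $C$ independent of $\veps$. This follows from
\eqref{chi1}, \eqref{A2c} and Theorem~\ref{T2.2}(i), respectively. Fix $\veps$ so that all
three are at most $\lambda/10$.

Let $X=\{y\in I\mid|q(y)|\le e^{-\lambda/4}\}$. Since $d\mu=e^{u_I}|q|^{-2}\,d\nu$, we have,
for $\lambda_0$ large,
\[
\mu(I\setminus X)\le6\lambda|I|\,e^{g_I+\lambda/10+\lambda/2}\le|I|\,e^{\lambda+g_I}.
\]
Let $E$ consist of the points of $I$ at distance at most $e^{-\lambda}|I|$ from $X$. This
set is $\lambda$-thick, so $c(I,\lambda)\le\Cp_I(E)$. By Cauchy's estimate,
$|q'|\le e^{\lambda/10}/(\veps|I|)$ on $I$. Thus on $E$, for $\lambda_0$ large,
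\[
|q|\le e^{-\lambda/4}+\veps^{-1}e^{-9\lambda/10}\le e^{-\lambda/5}.
\]
This says that $u-u_I\ge2\lambda/5$, and so $h\ge\lambda/4$ on $E$.

Let $h_\lambda=\min((h-\lambda/8)_+,\lambda/8)$. Apply Lemma~\ref{LA.4}(ii) to
$8h_\lambda/\lambda$, and integrate in $x$ and $\lambda$. The contribution of Part 1 to
$B_n$ is then at most
\begin{equation}\label{part1}
C\int_{\lambda_0}^\infty\|h_\lambda\|^2\,\frac{d\lambda}\lambda
+Cn\int_{\lambda_0}^\infty\bigl|\{y\in[0,1)\mid h(y)>\lambda/8\}\bigr|\,d\lambda .
\end{equation}
The second term is at most $Cn\int(h-1)_+\,dx\le Cn\int\Psi(h)\,dx$. For the first, we use
Maz'ya's truncation argument. The number $|h_\lambda(x)-h_\lambda(y)|$ is the length of
the part of $(\lambda/8,\lambda/4)$ that lies between $h(x)$ and $h(y)$. It is at most
$|h(x)-h(y)|$, and its integral against $d\lambda/\lambda$ is at most
$|h(x)-h(y)|\log2$. By \eqref{Douglas}, the first term is at most $C\|h\|^2$. So by
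\eqref{budget}, \eqref{part1} is at most $CR_n$.

\smallskip
\noindent\underline{Part 2: $\lambda\ge\lambda_0$ and $\eta(5I)>\veps^4(1+\lambda)^2$.}
Since $c\le1$, Lemma~\ref{LA.3} bounds this contribution by $C|\eta|\le CR_n$.

\smallskip
\noindent\underline{Part 3: $\lambda<\lambda_0$.}
Let $m(x)=\eta(5I_{x,\lambda_0})$. We claim that
\begin{equation}\label{part3}
\int_0^{\lambda_0}c(I_{x,\lambda},\lambda)\,d\lambda\le Cm(x).
\end{equation}
Since $c\le1$, we may suppose that $m(x)$ is smaller than any given absolute constant.
Theorem~\ref{T2.2}(ii), applied to the subintervals of $I$ of length $1/n$, then gives
$|u-u_I|\le Cm(x)^{1/2}\le1$ on $I$. Take $t=u_I$ in \eqref{Hvar}, and write
$g-t=(u-u_I)+f$. By \eqref{chi2},
\[
H(I)\le C\bigl(m(x)+\tau(I)/|I|\bigr)\le Cm(x).
\]
By \eqref{cH}, the integrand in \eqref{part3} vanishes for $\lambda\ge Cm(x)$, which proves
the claim. So Part 3 contributes at most $Cn\int m\,dx\le C|\eta|\le CR_n$.
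\end{proof}

\section{Cancelling the Peaks}\label{s3}

In this section, we prove that $R_n\le C(A_n+B_n)$. We compare $\mu$ with a weight
$e^{v+k}$, where $v$ follows the local means of $g$, and $k\ge0$ is large on the peaks of
$\mu$. The letters $v$, $h$, $\nu$ and $\eta$ now take new meanings.

For a continuous periodic real $h$, let
\[
K_n(x;h)=\sup\Bigl\{|Q(e^{2\pi ix})|^2\Bigm|\deg Q<n,\ \int|Q|^2e^h\,dx\le1\Bigr\}
\]
be the diagonal of the Christoffel--Darboux kernel of $e^h\,dx$. The following argument is
due to M\'at\'e and Nevai \cite{MN}.

\begin{lemma}\label{L3.1}
For $0<y\le1/n$, we have $K_n(x;h)\le Cy^{-1}e^{-P_yh(x)}$.
\end{lemma}

\begin{proof}
Reflecting zeros, we may suppose that $Q$ has none in $\bbD$. Let $z=e^{2\pi ix}$ and
$r=e^{-2\pi y}$. For $|a|\ge1$,
\[
|rz-a|^2-r|z-a|^2=(1-r)(|a|^2-r)\ge0 .
\]
So $|Q(z)|^2\le r^{-n}|Q(rz)|^2$. Let $D$ be the outer function with $|D|^2=e^h$. Then $QD$
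is in the unit ball of $H^2$, so $|Q(rz)|^2e^{P_yh(x)}\le(1-r^2)^{-1}$.
\end{proof}

\begin{proposition}\label{P3.2}
Let $v$ and $k\ge0$ be continuous, periodic and real, and let $M\ge2$. Put
$d\nu_1=(e^{g-v}-M)_+\,dx+e^{-v}\,d\mu_\s$. Then
\begin{equation}\label{det}
R_n\le2\|v+k\|^2+n\int\bigl(k+C_M\Psi(g-v)\bigr)\,dx+M\int K_n(\,\cdot\,;v+k)\,e^v\,d\nu_1,
\end{equation}
where $C_M$ depends only on $M$.
\end{proposition}

\begin{proof}
Let $h=v+k$, $\omega=\min(M,\max(e^{g-v},M^{-1}))$ and $d\mu_0=e^h\omega\,dx$. Then
$\mu\le\mu_0+e^v\nu_1$, and the kernel of $\mu_0$ is at most $MK_n(\,\cdot\,;h)$ on the
diagonal. Use $\log\det(1+T)\le\operatorname{Tr}T$ for $T\ge0$, in the basis of orthonormal
polynomials of $\mu_0$. This gives
\[
\log\Delta_n(\mu)\le\log\Delta_n(\mu_0)+M\int K_n(\,\cdot\,;h)\,e^v\,d\nu_1 .
\]
By Heine's formula, $\Delta_n(\mu_0)$ is the integral of $\prod_{i<j}|z_i-z_j|^2/n!$
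against $\mu_0^{\otimes n}$. So by the Schwarz inequality,
\[
\Delta_n(\mu_0)^2\le\Delta_n(e^{2h}\,dx)\,\Delta_n(\omega^2\,dx).
\]
After normalizing $e^{2h}\,dx$, \eqref{Rn} and \eqref{sz2} give
$\log\Delta_n(e^{2h}\,dx)\le2n\int h\,dx+4\|h\|^2$. Hadamard's inequality gives
$\log\Delta_n(\omega^2\,dx)\le n\int(\omega^2-1)\,dx$. Therefore
\[
\log\Delta_n(\mu_0)-n\int g\,dx
\le2\|h\|^2+n\int\bigl[k+\tfrac12(\omega^2-1)-(g-v)\bigr]\,dx .
\]
Finally, $\frac12(\omega^2-1)-(g-v)\le C_M\Psi(g-v)$. For $|g-v|\le\log M$ this is Taylor's
formula, and otherwise the left side is at most $M^2+|g-v|$.
\end{proof}

\begin{proof}[Proof of the upper bound in Theorem~\ref{T1.2}]
Let $W=A_n+B_n$. Lemma~\ref{LA.2}, applied to $g$ with $\veps=1$, gives $v$ and $\eta$ with
\begin{equation}\label{vW}
\|v\|^2+n\int\Psi(g-v)\,dx+|\eta|\le CA_n .
\end{equation}
Put $d\nu=e^{-v}\,d\mu$, and write $I=I_{x,\lambda}$. Call $(x,\lambda)$ exceptional if
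$\eta(5I)>(1+\lambda)^2$. For the other pairs, \eqref{A2c} gives
\begin{equation}\label{close}
\sup_I|v-g_I|\le C_1(1+\lambda).
\end{equation}
Let $\tilde c(x,\lambda)=1$ for exceptional pairs, and $\tilde c(x,\lambda)=c(I,\lambda)$
otherwise. By Lemma~\ref{LA.3},
\begin{equation}\label{ctilde}
n\int_0^1\!\int_0^\infty\tilde c(x,\lambda)\,d\lambda\,dx\le CW .
\end{equation}
For every pair, there is a $\lambda$-thick set $E_I\subset I$ with
\begin{equation}\label{EI}
\Cp_I(E_I)\le2\tilde c(x,\lambda),\qquad
\nu(I\setminus E_I)\le n^{-1}e^{C_2(1+\lambda)},
\end{equation}
where $C_2=C_1+2$. For exceptional pairs, take $E_I=I$. For the others, use \eqref{cdef},
\eqref{cH} and \eqref{close}.

\smallskip
\noindent\underline{Step 1: Long intervals.}
We may assume that $n\ge8$, and that $\tilde c=0$ whenever $|I|\ge\frac18$. To see this,
replace $n$ by $mn$, and $\mu$ by the measure $S\mapsto m^{-1}\mu(\{mx\mid x\in S\})$. The
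new Toeplitz matrix is a direct sum of $m$ copies of the old one, so $R_n$ is multiplied
by $m$. By a change of variables, so are $A_n$ and $B_n$.

For the new measure, if $m\ge8$ and $|I|\ge\frac18$, then $H(I)$ is bounded independently
of $m$, while $1+\lambda=mn|I|\ge mn/8$. Also, by \eqref{vW},
$\eta(5I)\le13|I|\,|\eta|\le CmA_n|I|$, with $A_n$ the old value. For large $m$, this is
less than $(mn|I|)^2$, and so $\tilde c=0$.

\smallskip
\noindent\underline{Step 2: One cover for each level.}
Let $J\ge0$ be the least integer with $2^J\ge n/8$. For $0\le j\le J$, let
$N_j=\lceil n2^{-j}\rceil\le2n2^{-j}$. By averaging, there are $x_j$ and $\lambda_j$, with
$2^j<1+\lambda_j<2^{j+1}$, such that
\[
4^j\sum_{i=1}^{N_j}\tilde c\Bigl(x_j+\frac i{N_j},\lambda_j\Bigr)
\le2n\int_0^1\!\int_{2^j-1}^{2^{j+1}-1}\tilde c(x,\lambda)\,d\lambda\,dx .
\]
Let $\mathcal F_j$ be the family of the corresponding $N_j$ intervals. By \eqref{ctilde}
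and \eqref{EI},
\begin{equation}\label{sumcap}
\sum_{j=0}^J4^j\sum_{I\in\mathcal F_j}\Cp_I(E_I)\le CW .
\end{equation}
Let $F_j=\bigcup_{I\in\mathcal F_j}(E_I+\bbZ)$ and $F=\bigcup_jF_j$. By Step 1,
$F_J=\emptyset$. Any interval $L$ with $|L|\le2^j/n$ is covered by a bounded number of
integer translates of members of $\mathcal F_j$. So by \eqref{EI},
\begin{equation}\label{offF}
\nu(L\setminus F_j)\le Cn^{-1}\exp(C_22^{j+1}).
\end{equation}

\smallskip
\noindent\underline{Step 3: The function $k$.}
For each nonempty $E_I$, let $\psi_I$ be given by Lemma~\ref{LA.4}(i); otherwise let
$\psi_I=0$. With $C_3=8+16C_2$, define
\[
k(x)=\max\bigl\{C_32^j\psi_I(x+l)\bigm|0\le j\le J,\ I\in\mathcal F_j,\ l\in\bbZ\bigr\}.
\]
This function is continuous and periodic. We have
$|\max a_i-\max b_i|^2\le\sum|a_i-b_i|^2$, and $n|I|\le2^{j+1}$ for $I\in\mathcal F_j$. So
\eqref{Douglas} and \eqref{sumcap} give
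\begin{equation}\label{kW}
\|k\|^2+n\int k\,dx\le CW .
\end{equation}
We apply Proposition~\ref{P3.2} with $M=2e^{2C_1}$. Put $G=K_n(\,\cdot\,;v+k)\,e^v$. By
\eqref{vW} and \eqref{kW}, it remains to prove that
\begin{equation}\label{goal}
\int G\,d\nu_1\le CW .
\end{equation}
By Lemma~\ref{L3.1} and \eqref{A2b},
\begin{equation}\label{Gbound}
G(x)\le Cy^{-1}e^{-P_yk(x)}\qquad(0<y\le1/n).
\end{equation}

\smallskip
\noindent\underline{Step 4: The integral over $F$.}
Let $x\in E_I$ with $I\in\mathcal F_j$, and take $y=e^{-\lambda_j}/n$. By thickness, $x$
lies in an interval of length $y$ on which $k\ge C_32^j$. Seen from $x+iy$, this interval
has harmonic measure at least $\frac14$. So \eqref{Gbound} gives
\[
G\le Cn\exp(2^{j+1}-C_32^{j-2})=Cn\exp(-C_22^{j+2})\quad\text{on }E_I .
\]
By \eqref{offF} at level $j+1$, it follows that $\int_{E_I\setminus F_{j+1}}G\,d\nu\le C$
for $j<J$. Now $\nu_1\le\nu$ and $F=\bigcup_{j<J}(F_j\setminus F_{j+1})$. So the part of
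\eqref{goal} over $F$ is at most $C$ times the number of nonempty sets $E_I$. Each of these
has $4^j\Cp_I(E_I)\ge4^j/(\lambda_j+2)\ge\frac13$. By \eqref{sumcap}, their number is at
most $CW$.

\smallskip
\noindent\underline{Step 5: The integral off $F$.}
Let $\beta(x)=n\,\nu_1(I_{x,0}\setminus F)$. By \eqref{Gbound} with $y=1/n$, we have
$G\le Cn$. So the rest of \eqref{goal} is at most $Cn\int\beta\,dx$. By \eqref{offF} with
$j=0$, we have $\beta\le C_4$, and we may take $C_4\ge4M$.

Suppose that $0<\lambda\le1$ and $\tilde c(x,\lambda)=0$. Then $H(I)\le\lambda$. By
\eqref{close} and \eqref{chi1},
\[
(e^{g-v}-M)_+\le e^{2C_1}(e^{g-g_I}-2)_+\le M\chi(g-g_I)\quad\text{on }I .
\]
Therefore
\[
\nu_1(I)\le M\biggl[\int_I\chi(g-g_I)\,dx+e^{-g_I}\mu_\s(I)\biggr]
=M|I|\,(e^{H(I)}-1)\le\frac{4M\lambda}n ,
\]
and so $\beta(x)\le C_4\lambda$. Consequently, for $0<\lambda<\beta(x)/C_4$, we have
$\tilde c(x,\lambda)\ne0$, and then $\tilde c(x,\lambda)\ge\frac13$ by \eqref{cH}. Thus
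\[
\beta(x)\le3C_4\int_0^1\tilde c(x,\lambda)\,d\lambda .
\]
By \eqref{ctilde}, $n\int\beta\,dx\le CW$. This proves \eqref{goal}, and with it the
theorem.
\end{proof}

\section{Power Decay}\label{s4}

In this section, constants may depend on $\gamma$ and $\mu$.

\begin{proof}[Proof of Theorems~\ref{T1.3} and \ref{T1.4}]
Each of the conditions on $\alpha$ implies $\alpha\in\ell^2$, and hence the Szeg\H{o}
condition. So we may assume that condition. Then $\log\rho_k^{-2}\asymp|\alpha_k|^2$, and by
\eqref{Rn} and Theorem~\ref{T1.2},
\begin{equation}\label{sum}
A_n+B_n\asymp\sum_k\min(k+1,n)\,|\alpha_k|^2 .
\end{equation}
Theorem~\ref{T1.3} follows, since $\sum_nn^{\gamma-2}\min(k+1,n)\asymp(k+1)^\gamma$. The
first part of Theorem~\ref{T1.4} follows from $n\delta_n\le R_n=\sum_{j<n}\delta_j$. For
the last part, note that $\sum_{k\le n}k|\alpha_k|^2=O(\log n)$ implies
$n\sum_{k\ge n}|\alpha_k|^2=O(\log n)$, by summation over dyadic blocks, and use
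\eqref{sum}.
\end{proof}

We end with two results on singular measures.

\begin{theorem}\label{T4.1}
If $\delta_n=O(n^{-\gamma})$ with $0<\gamma<1$, then $\mu_\s$ is carried by a set of packing
dimension at most $1-\gamma$.
\end{theorem}

{\it Remark.} This strengthens the conclusion about $\mu_\s$ in \cite{DGO}. We do not
recover the bounds on transfer matrices proved there.

\begin{proof}
By Jensen's inequality, $H(I)\ge\log(\mu(I)/\int_Iw\,dx)$. So for $\mu_\s$-a.e.\ $x$, we
have $H(I)\to\infty$ as $I$ shrinks to its center $x$. Thus $\mu_\s$ is carried by the union
of the sets
\[
X_m=\bigl\{x\bigm|H([x-\tfrac1{4n},x+\tfrac1{4n}])>4\text{ for all }n\ge m\bigr\}.
\]
By \eqref{Hvar}, $|I|H(I)$ increases with $I$. So if $n\ge m$, $\dist(x,X_m)<1/4n$ and
$\lambda\le1$, then $H(I_{x,\lambda})>1$. By \eqref{cH}, these $x$ fill a set of measure at
most $3B_n/n=O(n^{-\gamma})$ per period. Hence $X_m\cap[0,1)$ has upper box dimension at
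most $1-\gamma$.
\end{proof}

\begin{theorem}\label{T4.2}
Let $0<d<1$. Let $\sigma$ be a probability measure on the circle with
$\sigma([x-r,x+r])\asymp r^d$ for all $x$ in its support $S$ and all $0<r\le1$. If
$d\mu=\frac12(dx+d\sigma)$, then as $n\to\infty$,
\[
\sum_{k\ge n}|\alpha_k|^2\asymp n^{d-1}(\log n)^{2-d}.
\]
\end{theorem}

\begin{proof}
For $r\le1$, the $r$-neighborhood of $S$ has measure $\asymp r^{1-d}$ per period. So
$\sigma$ is singular, $g$ is constant, and $A_n=0$. Let $I=I_{x,\lambda}$. By \eqref{cH},
$c(I,\lambda)\neq0$ only if $\sigma(I)>(e^\lambda-1)|I|$. This requires that $I$ meet $S$
and that $\lambda\le\log(n+2)$.

Conversely, let $n$ be large, $\lambda\le\frac12(1-d)\log n$ and $\dist(x,S)\le|I|/4$. Then
$\sigma(I)\asymp|I|^d$ and $\sigma(I)\ge2e^\lambda|I|$. So every set $E$ allowed in
\eqref{cdef} has $\sigma(E)\ge\sigma(I)/2$. The normalized restriction of $\sigma$ to $E$
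then has bounded energy for the kernel $\log(|I|/|y-y'|)$. Hence $c(I,\lambda)$ is bounded
below.

Together, these bounds give
\[
R_n\asymp B_n\asymp n\int_0^{\log n}\Bigl(\frac{1+\lambda}n\Bigr)^{1-d}d\lambda
\asymp n^d(\log n)^{2-d}.
\]
Finally, $n\delta_n\le R_n$. If $m$ is a large fixed integer, then also
$mn\delta_n\ge R_{mn}-R_n\ge R_n$ for all large $n$.
\end{proof}

\appendix
\section{Four Real-Variable Lemmas}\label{App}

Orthogonal polynomials play no role in this appendix, and the techniques are known ones.
Lemma~\ref{LA.1} computes a Peetre $K$-functional by Lipschitz truncation, in the manner of
Haj{\l}asz \cite{Ha}. Lemma~\ref{LA.3} is a form of a covering estimate of
Brezis--Van Schaftingen--Yung \cite{BVY}. Lemma~\ref{LA.4} is classical. Throughout, $f$ is
real, periodic and locally integrable.

\begin{lemma}\label{LA.1}
With absolute constants, and the infimum over real periodic $v$,
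\[
A_n(f)\asymp\inf_v\Bigl\{\|v\|^2+n\int\Psi(f-v)\,dx\Bigr\}.
\]
\end{lemma}

\begin{proof}
By Minkowski's inequality, $A_n^{1/2}$ is subadditive. Clearly
$A_n(v)\le8\pi^2\|v\|^2$. For $a\ge0$,
\[
\int_\bbR\min\Bigl(\frac a{|t|+1/n},n\Bigr)^2dt\le4n\min(a^2,a).
\]
With $|f(x)-f(y)|\le2\max(|f(x)|,|f(y)|)$ and symmetry, this gives
\begin{equation}\label{A1a}
A_n(f)\le Cn\int\Psi(f)\,dx .
\end{equation}
Applying \eqref{A1a} to $f-v$ shows that $A_n(f)$ is at most $C$ times the infimum.

For the converse, take $f$ finite everywhere. Let $a(x)$ be the inner integral in
\eqref{An} for $f$, and let $b=8a/n$. Suppose that $t=|f(x)-f(x')|\ge1+n|x-x'|$. If
$|y-x|\le t/n$, then $|x-y|+1/n$ and $|x'-y|+1/n$ are both at most $2t/n$, while $f(y)$
differs from one of $f(x)$, $f(x')$ by at least $t/2$. Hence
$a(x)+a(x')\ge(2t/n)(n/4)^2$. So for all $x$ and $x'$,
\[
|f(x)-f(x')|\le1+n|x-x'|+b(x)+b(x').
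\]
The function $\ell(x)=\inf_y\{f(y)+b(y)+n|x-y|\}$ is therefore finite, periodic and
$n$-Lipschitz, and $f-1-b\le\ell\le f+b$.

Let $f_1=\min(\max(f,\ell),\ell+1)$. Then $|f-f_1|\le b$, so $n\int|f-f_1|\,dx\le8A_n(f)$.
By \eqref{A1a} and subadditivity, $A_n(f_1)\le CA_n(f)$. Since
$|f_1(x)-f_1(y)|\le1+n|x-y|$, the minimum in \eqref{An} for $f_1$ is always the first
entry. So by Parseval's identity,
\[
A_n(f_1)=\sum_k|\hat f_1(k)|^2\int_\bbR\frac{4\sin^2\pi kt}{(|t|+1/n)^2}\,dt
\ge C^{-1}\sum_k\min(|k|,n)\,|\hat f_1(k)|^2 .
\]
Let $v$ be the sum of the Fourier series of $f_1$ over $|k|\le n$. The result follows from
$\Psi(f-v)\le|f-f_1|+|f_1-v|^2$.
\end{proof}

\begin{lemma}\label{LA.2}
Let $0<\veps\le1$. There are a continuous periodic real function $v$ and a periodic
measure $\eta$ such that, for all $y>0$ and all intervals $I$,
\begin{gather}
\|v\|^2+n\int\Psi(f-v)\,dx+|\eta|\le C\veps^{-1}A_n(f),\label{A2a}\\
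|P_yv-v|\le2\pi\veps ny,\label{A2b}\\
\sup_I|v-f_I|\le C\Bigl(1+\veps n|I|+\eta(I)^{1/2}+\frac{\eta(I)}{n|I|}\Bigr).\label{A2c}
\end{gather}
\end{lemma}

\begin{proof}
The functional $\|v\|^2+\veps n\int\Psi(f-v)\,dx$ is convex, continuous and coercive on real
periodic $H^{1/2}$. Let $v$ be a minimizer, and let $d\eta=d\eta_v+n\Psi(f-v)\,dx$.
Lemma~\ref{LA.1} gives \eqref{A2a}.

The Euler--Lagrange equation is $\Lambda v=\veps n\Psi'(f-v)$, where $\Lambda$ multiplies
$\hat v(k)$ by $|k|$. Thus $|\Lambda v|\le\veps n$, so $v$ is in $H^1$ and is continuous.
Since $\partial_yP_yv=-2\pi P_y\Lambda v$, we get \eqref{A2b}.

The gradient estimate for bounded harmonic functions gives
$|\partial_x^2P_yv|=|\partial_y^2P_yv|\le C\veps n/y$. Taking $y=|I|$, we see that on $I$, the
function $v$ is within $C\veps n|I|$ of an affine function. For affine functions, the
maximal and the mean deviation from the mean are comparable. So by \eqref{Poin},
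\[
\sup_I|v-v_I|\le C\veps n|I|+C\eta_v(I)^{1/2}.
\]
Finally, $|t|\le1+\Psi(t)$ gives $|v_I-f_I|\le1+\eta(I)/(n|I|)$.
\end{proof}

\begin{lemma}\label{LA.3}
Let $\eta$ be a periodic measure and $\theta>0$. The set of
$(x,\lambda)\in[0,1)\times(0,\infty)$ with $\eta(5I_{x,\lambda})>\theta(1+\lambda)^2$ has area
at most $C|\eta|/(\theta n)$.
\end{lemma}

\begin{proof}
Consider all such pairs with $x\in[0,N)$, where $N$ is an integer. The lengths
$\ell=(1+\lambda)/n$ are bounded by some $\ell_*$ independent of $N$, since
$\theta n^2\ell^2<(5\ell+1)|\eta|$. By Vitali's lemma, there are disjoint intervals $5I_j$
in the family such that every member $5I$ meets some $5I_j$ with $\ell\le2\ell_j$. Then
$(x,\lambda)$ lies in the rectangle $|x-x_j|\le8\ell_j$, $0<\lambda\le2n\ell_j$. The total
area of these rectangles is at most
\[
32n\sum_j\ell_j^2\le\frac{32}{\theta n}\sum_j\eta(5I_j)
\le\frac{32}{\theta n}\,(N+5\ell_*+1)\,|\eta| .
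\]
Divide by $N$ and let $N\to\infty$.
\end{proof}

\begin{lemma}\label{LA.4}
Let $E\subset I$ be a finite union of closed intervals of positive length.
\begin{enumerate}
\item[{\rm(i)}] There is a continuous $\psi\colon\bbR\to[0,1]$ of compact support, equal to
$1$ on $E$, with
\[
\iint_{\bbR^2}\frac{|\psi(x)-\psi(y)|^2}{(x-y)^2}\,dx\,dy+\frac1{|I|}\int_\bbR\psi\,dx
\le C\Cp_I(E).
\]
\item[{\rm(ii)}] If $\psi$ is continuous and real on $I$, and $\psi\ge1$ on $E$, then
\[
\Cp_I(E)\le C\iint_{I\times I}\frac{|\psi(x)-\psi(y)|^2}{(x-y)^2}\,dx\,dy
+\frac C{|I|}\int_I\psi^2\,dx .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
We may take $E\ne\emptyset$ and, by scaling, $I=[0,1]$. Consider the infimum of
$\|\phi\|_{H^{1/2}(\bbR)}^2$ over Schwartz functions with $\phi\ge1$ on $E$. By the dual
definition of capacity \cite[Theorem~2.2.7]{AH}, it is the reciprocal of the least energy
of a probability measure on $E$ for the kernel of $(1-d^2/dx^2)^{-1/2}$. On $[-1,1]$, this
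kernel is comparable to $1+\log(1/|x|)$. So the infimum is comparable to $\Cp_I(E)$.

For (i), take a near minimizer $\phi$, and put $\psi=\min(1,(2\phi-1)_+)$. Then
$\psi\le4\phi^2$ and $|\psi(x)-\psi(y)|\le2|\phi(x)-\phi(y)|$. For (ii), extend $\psi$ by
reflection at $0$ and $1$, and multiply by a fixed smooth cutoff. This extension is bounded
from $H^{1/2}(I)$ to $H^{1/2}(\bbR)$. Twice a fine enough mollification of it is an
admissible $\phi$.
\end{proof}

\end{document}
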